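\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{fed}{\textbf{Definition}}[section]
\newtheorem{thm}[fed]{\textbf{Theorem}}
\newtheorem{lemma}[fed]{\textbf{Lemma}}
\newtheorem{prop}[fed]{\textbf{Proposition}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\mer}{\mathfrak{m}}
\newcommand{\lon}{\mathfrak{l}}
\numberwithin{equation}{section}

\begin{document}
\parindent=0pt
\parskip=4pt

\title{Right-handedness of convex energy surfaces\\ and Arnold's $J^+$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

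\section{Introduction}

A periodic orbit of a planar Hamiltonian system is both a curve in the plane and a knot in the energy hypersurface. Cieliebak, Frauenfelder and van Koert \cite{CFK} used Arnold's invariant $J^+$ of plane curves \cite{Ar} to define two invariants $\J_1,\J_2$ of families of periodic orbits in Stark-Zeeman systems. This class contains the restricted three-body problem and Hill's lunar problem, and $\J_2$ is $J^+$ of the Levi-Civita regularized curve. Over the whole class there are no constraints: every even value of $\J_2$ and every knot type occurs. For celestial mechanics one would like to know more.

\textbf{Question: }\emph{How are the trajectories of a given system knotted and linked, and what does $\J_2$ measure?}

Ghys \cite{Gh} calls a flow on $S^3$ \emph{right-handed} if any two of its invariant measures link positively (Definition~\ref{def:rh}). This is a very strong property. For instance, every finite collection of periodic orbits then binds an open book whose pages are global surfaces of section. It is also hard to verify, because it concerns all pairs of trajectories, periodic or not. We show that for a large class of Reeb flows it is decided by the periodic orbits of lowest index.

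Call a contact form on $S^3$ \emph{positively rotating} if there are $\kappa,C>0$ such that, in a global trivialization of the contact structure, the linearized Reeb flow turns every vector at least $\kappa T-C$ times in time $T$. Strictly convex energy surfaces and geodesic flows of positively curved spheres have this property.

\textbf{Theorem A: }\emph{The Reeb flow of a positively rotating tight contact form on $S^3$ is right-handed if and only if every periodic orbit of Conley-Zehnder index at most $2$ has positive self-linking number.}

No nondegeneracy is assumed. A closed hypersurface in $\R^4$ is \emph{strictly convex} if its second fundamental form is positive definite. In that case there are no orbits of index at most $2$, and we obtain

\textbf{Theorem B: }\emph{The Hamiltonian flow on every strictly convex energy surface in $\R^4$ is right-handed.}

This answers the Question for several classical systems.

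\textbf{Theorem C: }\emph{Suppose that the Levi-Civita regularized energy surface of a planar Stark-Zeeman system is strictly convex in suitable symplectic coordinates. Let $K\subset\C^*$ be a simple periodic orbit which is a generic immersion, and let $T$ be the action of its lift $\gamma\subset S^3$. Then $\gamma$ bounds a global surface of section of some genus $g$, and
$$\J_2(K)=2g,\qquad C^{-1}T^2-C\le\J_2(K)\le CT^2,$$
where $C$ depends only on the energy surface.}

By theorems of Liu and Salom\~ao, Theorems B and C apply at all energies below the first critical value to Hill's lunar problem \cite{LS2} and to the restricted three-body problem with equal masses \cite{LS1}. They also apply near a sufficiently light primary \cite{AFFHK}.

The closest earlier work is by Florio and Hryniewicz \cite{FH}. They prove right-handedness of dynamically convex flows under a quantitative condition, which for convex surfaces is a pinching inequality between curvature and return time. Theorem B removes the pinching. Dehornoy \cite{De} and Dehornoy and Rechtman \cite{DR} settled handedness for geodesic flows of hyperbolic orbifold spheres and of spheres of revolution. On convex surfaces, Hofer, Wysocki and Zehnder \cite{HWZ98} and Hryniewicz \cite{Hr} constructed disk-like global surfaces of section. Recently Hryniewicz, Salom\~ao and Siefring \cite{HSS} found transverse knot types that cannot occur as orbits there.

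The proof of Theorem A is a descent, modelled on the termination of adjunction for rational surfaces. Section~\ref{sec:prelim} collects the tools. In Section~\ref{sec:genus} we show that a periodic orbit satisfies Bennequin's equality if it links nonnegatively with all orbits of smaller braid index about a fixed axis. In Section~\ref{sec:descent} we use surgery to replace such an orbit by shorter ones without increasing linking numbers. Section~\ref{sec:rh} combines the two steps and passes from periodic orbits to invariant measures. Theorem C is proved in Section~\ref{sec:J}.

\section{Linking of Reeb orbits}\label{sec:prelim}

\subsection{Rotation numbers and right-handedness}

Contact forms on $S^3$ are assumed tight. We write $R$ for the Reeb field and $\phi^t$ for its flow, and we measure angles in full turns. An \emph{orbit} is an embedded periodic orbit. An \emph{orbit set} is a finite collection of orbits with positive integer multiplicities, and its action $\A$ is the weighted sum of the periods.

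Let $\rho(\gamma)$ be the rotation number of the linearized flow along an orbit $\gamma$ in a global trivialization. The Conley-Zehnder index is at most $2$ exactly when $\rho\le1$. The rotation number in the Seifert framing is
$$\theta(\gamma)=\rho(\gamma)+\slk(\gamma).$$
The self-linking number $\slk(\gamma)$ is odd, and Bennequin's inequality says $\slk(\gamma)\le 2g(\gamma)-1$, where $g$ is the Seifert genus. For orbits $a\ne b$ we put
$$a\cdot b:=\lk(a,b),\qquad a\cdot a:=\theta(a),$$
and extend bilinearly to orbit sets. The same definition works, with rational linking numbers, in a rational homology sphere.

For a positively rotating form we have $\rho\ge\kappa\A>0$ on all orbits. So the forms satisfying the condition in Theorem A make up the class
$$\CC:=\{\lambda\text{ positively rotating}\mid\theta(\gamma)>0\text{ for all orbits with }\rho(\gamma)\le1\}.$$

If $\phi^T(p)$ is near $p$, let $k(T,p)$ be the loop obtained by closing up the trajectory with a short, almost straight arc. Different choices of arcs change $\lk(k(T,p),k(S,q))$ by $O(T+S)$. We use the formulation of right-handedness in \cite{FH}.

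\begin{fed}\label{def:rh}
The flow is \emph{right-handed} if $\theta>0$ on all orbits and the following holds. For any ergodic invariant probability measures $\mu_1,\mu_2$ not carried by the same orbit, and $\mu_1\times\mu_2$-almost all $(p,q)$,
$$\liminf\frac{\lk\bigl(k(T,p),k(S,q)\bigr)}{TS}>0$$
as $T,S\to\infty$ with $\phi^T(p)\to p$ and $\phi^S(q)\to q$.
\end{fed}

\subsection{Making the flow linear near an orbit}

\begin{lemma}\label{lem:linear}
Let $\gamma$ be a nondegenerate orbit of period $A$, let $s<\theta(\gamma)$ be an integer, and let $\vartheta>s$ be irrational. There are coordinates $(t,w=re^{2\pi i\varphi})\in\R/\Z\times\C$ on a tube around $\gamma$, with $\varphi={\rm const}$ the Seifert framing, and contact forms $\lambda_j$ with the following properties.
\begin{itemize}
\item[(a)] $\lambda_j=\lambda$ outside tubes shrinking to $\gamma$, and $R_j\to R$ uniformly. Moreover, $\lambda_j$ is isotopic to $\lambda$ through contact forms positive on $\gamma$.
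\item[(b)] Near $\gamma$ we have $\lambda_j=x_1dt+x_2d\varphi$ with $x_2=\pi r^2$ and $x_1=A-\vartheta x_2$.
\item[(c)] There is $c>0$ with $d\varphi/dt\ge s+c$ along $R_j$ in a tube independent of $j$.
\end{itemize}
\end{lemma}

{\bf Proof: }
Near $\gamma$ the symplectization is an open subset of $T^*S^1\times\C$. So we can write $\lambda=(A-H(t,w))dt+x_2d\varphi$ with $H=O(r^2)$, and then $d\varphi/dt=\p H/\p x_2$.

An elliptic or hyperbolic element of $\widetilde{SL}_2(\R)$ with positive rotation number is the endpoint of a path generated by a periodic positive definite Hamiltonian. In the elliptic case this is clear. In the hyperbolic case, note that $-{\rm diag}(a,a^{-1})$ is a product of quarter turns for two conformal structures. Apply this to the linearized flow with $s$ turns subtracted. After changing coordinates by a contractible loop of linear symplectic maps, the quadratic part of $H$ exceeds $sx_2$ for $w\neq0$.

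Now replace $H$ by $\chi_j\vartheta x_2+(1-\chi_j)H$. Here $\chi_j(r)\in[0,1]$ equals $1$ near $0$, vanishes for $r\ge1/j$, and satisfies $|r\chi_j'|\le1/j$. For large $j$ this gives (a)--(c).
\hfill$\square$

\subsection{Embedded contact homology}

Let $Y$ be a rational homology sphere with a nondegenerate contact form. We use the following facts about embedded contact homology over $\Z/2$; see \cite{Hu1} for background. A \emph{tower} is a graded $\Z/2[U]$-module isomorphic, up to a shift, to $\Z/2[U,U^{-1}]/U\Z/2[U]$ with $\deg U=-2$.

{\bf (E1) }The complex of $ECH(Y,\Gamma)$ is generated by orbit sets in the class $\Gamma\in H_1(Y)$ whose hyperbolic orbits have multiplicity one. The differential counts holomorphic currents in $\R\times Y$ of ECH index $1$. The map $U$ counts currents of index $2$ through $(0,z)$, for any generic $z\in Y$. A current which is not $\R$-invariant is called \emph{nontrivial}, and it strictly decreases the action. By \cite{Ta,KLT} there are isomorphisms of relatively graded $\Z/2[U]$-modules
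$$ECH(Y,\Gamma)\cong\widehat{HM}{}^{-*}(Y,\mathfrak s)\cong HF^+(-Y,\mathfrak s),\qquad\mathfrak s=\mathfrak s_\xi+\PD(\Gamma).$$
In particular, $ECH(S^3)$ is a tower starting in degree $0$.

{\bf (E2) }For a holomorphic current from $\alpha$ to $\beta$ and any orbit $\nu$,
\begin{equation}\label{eq:mono}
\alpha\cdot\nu\ge\beta\cdot\nu .
\end{equation}
More precisely, discard the covers of $\R\times\nu$. The difference of the two sides is then a sum of three kinds of terms: the intersection number with $\R\times\nu$, a term $j\theta(\nu)-{\rm wind}$ for each positive end at $\nu^j$, and a term ${\rm wind}-j\theta(\nu)$ for each negative end at $\nu^j$. All of them are nonnegative, by positivity of intersections and the winding bounds of \cite{HWZ95}. This is Hutchings' linking filtration \cite{Hu2}.

{\bf (E3) }Let $W$ be an exact symplectic cobordism from $Y_+$ to $Y_-$ and let $B\in H_2(W,\p W)$. The spin-c structure $\mathfrak s_\omega+\PD(B)$ induces a homogeneous $U$-equivariant map $\Phi_B$ on $ECH$. Below any action level it is induced by a chain map with two properties. A coefficient vanishes if there is no broken holomorphic current in class $B$ between the two orbit sets. It equals $1$ if the only such current is a union of covers of product cylinders. This is \cite[Theorem 1.9]{HT}, read one spin-c structure at a time; see also \cite{CG}. If $b_1(W)=b^+(W)=0$ and $Y_-=S^3$, then $\Phi_B$ is onto, since it is an isomorphism in high degrees \cite[Section 39]{KM}.

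\section{The genus of a periodic orbit}\label{sec:genus}

\begin{prop}\label{prop:genus}
Let $\lambda$ be nondegenerate, and let $P$ be an orbit with $\theta(P)>0$ which bounds a disk-like global surface of section. Let $\gamma\ne P$ be an orbit and put $n=\gamma\cdot P\geq1$. Suppose that $a\cdot\gamma\ge0$ for all orbits $a\ne P$ with $a\cdot P<n$. Then $\slk(\gamma)=2g(\gamma)-1$.
\end{prop}

We will close up the exterior of $\gamma\cup P$ to a fibered manifold, in the spirit of \cite{KM2}, and use two theorems about a closed oriented $3$-manifold $M$.

{\bf (T1) }If $M$ is irreducible, the unit ball of the dual Thurston norm is the convex hull of the classes $c_1(\mathfrak s)$ with nonzero monopole Floer homology $HM(M,\mathfrak s)$ \cite[Section 41.4]{KM}.

{\bf (T2) }Let $\mathcal X$ be a volume preserving vector field with nondegenerate closed orbits, transverse to a fibration $M\to S^1$ of class $\sigma$ with connected fiber of genus $G\ge2$. Let $\eu$ be the Euler class of $TM/\R\mathcal X$. Suppose that $HM(M,\mathfrak s)\ne0$ and $c_1(\mathfrak s)=\eu+2\PD(u)$ with $0<\sigma(u)<G-1$. Suppose also that the flux class $[i_{\mathcal X}{\rm vol}]$ is a negative multiple of $c_1(\mathfrak s)$. Then $u\in H_1(M;\R)$ is represented by an orbit set of $\mathcal X$.

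Statement (T2) follows from the isomorphism of Lee and Taubes \cite[Theorem 1.1]{LT} with periodic Floer homology, together with the comparison of positively monotone and exact perturbations in \cite[Section 31]{KM}.

{\bf Proof of Proposition~\ref{prop:genus}: }
{\em Step 1: A flow on the link exterior. }Apply Lemma~\ref{lem:linear} at $P$ with $s=0$, and at $\gamma$ with any $s<\theta(\gamma)$. Let $Z$ be the complement of thin invariant tubes around $P$ and $\gamma$ on which $\lambda_j$ has the form (b). The classes $\sigma=\lk(\cdot,P)$ and $\ell=\lk(\cdot,\gamma)$ form a basis of $H^1(Z)$.

Represent $\sigma$ by a closed $1$-form $\beta$ on $S^3\setminus P$ which equals $d\varphi$ near $P$. Every trajectory in $S^3\setminus P$ crosses the surface of section. Hence $\beta(R)$ has positive mean for every invariant probability measure there. The functions $\beta(R_j)$ have a common positive lower bound near $P$, and they converge to $\beta(R)$ uniformly away from $P$. Taking weak limits of measures, we see that for large $j$ the mean of $\beta(R_j)$ over any invariant probability measure in $Z$ exceeds a fixed positive constant.

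The closed orbits of $R_j$ in $Z$ with $\sigma<n$ therefore have bounded period. As $j\to\infty$ they accumulate on covers of $P$ or of orbits $a$ with $a\cdot P<n$. So they all have $\ell\ge0$ once $j$ is large. Fix such a $j$.

{\em Step 2: Closing up. }The rotation of a disk by $1/n$ of a turn moves a noncentral point along a closed $n$-braid. The exterior of this braid and its axis is Seifert fibered by the suspension flow. It carries linking classes $\sigma,\ell$ as above, and both equal $n$ on a regular fiber. Add a handle to the base orbifold, call the result $Z'$, and pull back $\sigma,\ell$ under the map collapsing the handle.

Join $Z$ to $-Z'$ by two necks $T^2\times[0,1]$, matching meridians and Seifert longitudes. Both links have linking number $n$, so $\sigma$ and $\ell$ extend to the resulting closed manifold $M$. Extend $R_j$ and the Seifert flow to a volume preserving field $\mathcal X$ which is linear on each torus of the necks. In the neck at $P$, interpolate linearly between the two directions, so that $\sigma,\ell>0$ there. In the neck at $\gamma$, take any path of directions with $\sigma>0$. On that neck $\sigma$ takes values in $n\Z$. Therefore
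\begin{equation}\label{eq:short}
\text{every closed orbit of $\mathcal X$ with $\sigma<n$ has $\ell\ge0$.}
\end{equation}
The class $\sigma$ is primitive and positive on all invariant measures. By Schwartzman's theorem \cite{Sc} it is the class of a fibration transverse to $\mathcal X$ with connected fiber, of genus $G$ say.

{\em Step 3: The Thurston norm. }The necks are incompressible. So the Thurston norm $\|\cdot\|$ is the sum of the norms of the restrictions to $Z$ and $Z'$ \cite[Proposition 3.5]{EN}. In particular $2G-2=\|\sigma\|\ge\|\sigma\|_{Z'}=3n-1$, so $G>n$ and $M$ is irreducible.

For $\psi\in H^1(M;\R)$ put $\delta(\psi):=\|\psi\|+\eu(\psi)$, where $\eu$ is evaluated on the dual surface. Using the normal vector of the tori as boundary trivialization, $\eu$ also splits into contributions of $Z$ and $Z'$. If $\psi$ is positive on the fibers of $Z'$, it is represented there by a horizontal surface, so $Z'$ contributes nothing to $\delta(\psi)$.

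On $Z$ we use the disk bounded by $P$, punctured $n$ times by $\gamma$, and a Seifert surface of $\gamma$ with $n$ punctures. They give
$$\eu_Z(\sigma)=1-n,\qquad\|\sigma\|_Z\le n-1,\qquad\eu_Z(\ell)=-\slk(\gamma)-n.$$
A norm minimizing surface for $\ell$ in $Z$ can be chosen with boundary one longitude of $\gamma$ and $n$ coherently oriented meridians of $P$. Capping off the meridians creates no spheres, and shows that $\|\ell\|_Z\ge2g(\gamma)-1+n$. Thus for $\eps>0$,
\begin{equation}\label{eq:delta}
\delta(\ell)\ge2g(\gamma)-1-\slk(\gamma),\qquad\delta(\ell+\eps\sigma)\ge\delta(\ell)-2\eps(n-1).
\end{equation}

Let $\mathcal Q$ be the polytope of all $u\in H_1(M;\R)$ for which $\eu+2\PD(u)$ lies in the dual unit ball. Then $\delta(\psi)=-2\min_{\mathcal Q}\psi$. Choose a vertex $u$ of $\mathcal Q$ which minimizes $\ell+\eps\sigma$ for all small $\eps\ge0$. Suppose that $\slk(\gamma)<2g(\gamma)-1$. Then \eqref{eq:delta} gives
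$$\ell(u)<0,\qquad\sigma(u)\le n-1<G-1.$$
Moreover $\sigma(u)>0$. Indeed, $\sigma$ lies in the interior of a fibered cone \cite{Th}, so its minimum on $\mathcal Q$ is attained only at $0$. By (T1), $c:=\eu+2\PD(u)$ equals $c_1(\mathfrak s)$ for some $\mathfrak s$ with $HM(M,\mathfrak s)\ne0$.

{\em Step 4: Monotonicity. }The space $H_2(M;\R)$ is spanned by the duals of $\sigma$ and $\ell$ and by vertical tori in $Z'$. On these tori both $c$ and the flux vanish. By choosing the directions and the volume form in the neck at $\gamma$, we can make that neck contribute any pair of fluxes through the duals of $\sigma,\ell$ whose first entry is positive. Since $c$ is negative on the fiber, we can therefore make the flux class a large negative multiple of $c$.

A small Hamiltonian perturbation of the return map makes $\mathcal X$ nondegenerate. It preserves the flux class and \eqref{eq:short}. Now (T2) yields an orbit set with $\sigma<n$ and $\ell<0$, contradicting \eqref{eq:short}. With Bennequin's inequality this proves the proposition.
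\hfill$\square$

\section{Descent from a periodic orbit}\label{sec:descent}

The goal of this section is the following.

\begin{prop}\label{prop:descent}
Let $\lambda$ be nondegenerate, and let $\gamma$ be an orbit of genus $g$ with
$$\slk(\gamma)=2g-1,\qquad\theta(\gamma)>s:=\max(2g-1,0).$$
Let $P$ and $\nu$ be orbits different from $\gamma$, with $\gamma\cdot\nu\le0$. Then there is a nonempty orbit set $\alpha$ with
$$\A(\alpha)<\A(\gamma),\qquad\alpha\cdot P\le\gamma\cdot P,\qquad\alpha\cdot\nu\le\gamma\cdot\nu.$$
\end{prop}

The orbit set $\alpha$ will come from the negative ends of a holomorphic current in a surgered manifold. Until the last step of the proof we assume that near $\gamma$ the form $\lambda$ is as in Lemma~\ref{lem:linear}(b), with $\vartheta>s$ irrational and $A=\A(\gamma)$.

\subsection{Surgery on the orbit}

Let $\lon$ and $\mer$ be the Seifert longitude and the meridian of $\gamma$. Let $N$ be a large odd integer and put $\eta:=1/(N+\vartheta)$. Remove the thin tube $\{x_1>Nx_2\}$, and collapse the circles of class $N\mer-\lon$ on its boundary. The result is the manifold $Y$ obtained by $(-N)$-surgery on $\gamma$. In the coordinates
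$$y_1=x_2,\qquad y_2=Nx_2-x_1,\qquad\psi_1=\varphi+Nt,\qquad\psi_2=-t$$
we have
\begin{equation}\label{eq:model}
\lambda=y_1d\psi_1+y_2d\psi_2,\qquad y_1=\eta A+\eta y_2 .
\end{equation}
So $\lambda$ descends to a nondegenerate contact form on $Y$. Its orbits are the orbits of $S^3$ other than $\gamma$, together with the core $e=\{y_2=0\}$.

The core is elliptic, of period $\eta A$. Its rotation number is $-\eta$ in the framing $\tau$ given by $\psi_2={\rm const}$. It is homologous to $\mer$ and generates $H_1(Y)=\Z/N$, and a loop $a$ has class $(a\cdot\gamma)[e]$. The pairing in $Y$ is
\begin{equation}\label{eq:lkY}
a\cdot_Yb=a\cdot b+\frac{(a\cdot\gamma)(b\cdot\gamma)}{N},\qquad e\cdot_Yb=\frac{b\cdot\gamma}{N}\qquad(a,b\ne e).
\end{equation}
Likewise, the push-off of $e$ along $\tau$ has linking number $1/N$ with $e$.

\begin{lemma}\label{lem:filling}
$Y$ has an exact filling $W$ with $b_1=0$ and intersection form $(-N)$, in which $e$ bounds an embedded symplectic disk $D$. The disk is cylindrical near $Y$ and induces the framing $\tau$.
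\end{lemma}

{\bf Proof: }
The torus $\{x_1=(N-1)x_2\}$ is foliated by Legendrian knots of class $\lon-(N-1)\mer$. Legendrian surgery on one leaf amounts to cutting along the torus and regluing by a Dehn twist. It preserves the $T^2$-symmetry and shears the inner part of the moment cone, moving its edge from the ray through $(1,0)$ to the ray through $(N,1)$. The result is therefore the contact manifold $Y$, with $\gamma$ turned into $e$; compare \cite{BE}. Let $W$ be the ball with the corresponding Weinstein handle attached.

In $Y$, a parallel leaf is Legendrian isotopic to the belt sphere \cite[proof of Proposition 6.4.5]{Ge}. That leaf is also a longitude of $e$. Pushing it radially inwards shows that $e$ is its positive transverse push-off. The belt sphere bounds the Lagrangian cocore. So $e$ bounds a symplectic perturbation $D$ of the cocore \cite{El}, which we may take cylindrical near $Y$ after enlarging the collar and rescaling.

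The disk $D$ meets the generator of $H_2(W)$ once. Hence its framing has linking number $1/N$ with $e$, and so equals $\tau$.
\hfill$\square$

\subsection{Two classes in embedded contact homology}

\begin{lemma}\label{lem:nonzero}
For $0\le m<1/\eta$, the generator $e^m$ is not a boundary in the ECH complex of $Y$.
\end{lemma}

{\bf Proof: }
{\em Step 1: A cobordism to $S^3$. }View $(y_i,\psi_i)$ as action-angle coordinates on $\C^2$. By \eqref{eq:model}, Lemma~\ref{lem:filling} and the symplectic neighbourhood theorem, a neighbourhood of $D$ in $W$ is identified with $\{y_1\le\eta A+\eta y_2,\ y_2<\eps\}$, compatibly with the Liouville forms near $Y$. After adding an exact form to the Liouville form of $W$, the two forms agree on a smaller set of this kind.

Fix $\zeta\in(m\eta,1)$. Inside this set choose a toric domain $X$ whose moment image is convex and bounded by the two axes and a smooth curve. We ask that the curve start along the line $y_1=\zeta\eta A+\eta y_2$, and that its outer normals $(p,q)$ satisfy $p\ge0$ and $q\ge-\eta p$. Let $e'\subset\p X$ be the orbit $\{y_2=0\}$, so that $e'\cdot e'=-\eta$.

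An orbit in an invariant torus with primitive normal $(p,q)$ has linking number $q$ with $e'$, and action at least $p\zeta\eta A\ge-q\zeta A$. It follows that $\A(\beta)\ge-\zeta A\,(\beta\cdot e')$ for all orbit sets $\beta$ in $\p X$. In particular,
\begin{equation}\label{eq:none}
\text{no orbit set $\beta$ in $\p X$ has $\A(\beta)\le m\eta A$ and $\beta\cdot e'\le-1$.}
\end{equation}
This persists when we perturb $\p X$ slightly, away from $e'$, to make it nondegenerate.

Now $W\setminus{\rm int}X$ is an exact cobordism from $Y$ to $\p X$ with a product region joining $e$ to $e'$. Choose the almost complex structure to be a product there, and let $\Sigma$ be the product cylinder.

{\em Step 2: $\Phi_{m[\Sigma]}(e^m)=e'^m$ on the chain level. }Consider a broken current in class $m[\Sigma]$ from $e^m$ to some $\beta$. Intersect its levels with $\R\times e$, $\Sigma$ and $\R\times e'$, and add the winding terms as in (E2), now measured in the framing $\tau$. This framing extends along $\Sigma$. The current is homologous to $m\Sigma$ plus a chain in $\p X$. So the terms, all nonnegative, add up to $-m\eta-\beta\cdot e'$.

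Suppose some component does not cover one of these cylinders. In the highest level where this happens, such a component has a positive end at $e^j$ with $1\le j\le m$. The winding number of this end is at most $\lfloor-j\eta\rfloor=-1$, so it contributes at least $1-m\eta$. Hence $\beta\cdot e'\le-1$, contradicting \eqref{eq:none}. The current is therefore $m\Sigma$, and the claim follows from (E3).

{\em Step 3: $[e'^m]\ne0$. }Carry out the same construction, with the same $N$ and the same sufficiently thin $X$, starting from the axis of the ellipsoid $\{x_1+\vartheta x_2=A\}$. This gives a lens space $Y_0$ with exactly two orbits, both elliptic. Its differential vanishes, and its homology is a tower in each homology class. So $e^m$ spans the homology of $Y_0$ in its class and degree.

The orbit set $e'^m$ has ECH degree $m+\sum_{j=1}^m(2\lfloor-j\eta\rfloor+1)=0$. By (E3) the map $\Phi_{m[\Sigma]}$ for $Y_0$ is homogeneous and onto. Thus $[e'^m]=\Phi_{m[\Sigma]}[e^m]$ generates $ECH_0(S^3)\ne0$. Applying Step 2 to $Y$ now proves the lemma.
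\hfill$\square$

\begin{lemma}\label{lem:tower}
For large odd $N$, the module $ECH(Y,s[e])$ is a tower, and the degree of $e^{s+N}$ exceeds that of $e^s$ by $2(s+1-g)>0$.
\end{lemma}

{\bf Proof: }
Let $v$ be a nowhere vanishing section of the contact structure on $S^3$. Relative to the radial vector field, $v$ winds $2g-1$ times along $\lon$ and $-1$ times along $\mer$. The framing $\tau$ winds $1$ and $0$ times, respectively. Extending $v$ over the new solid torus gives
$$c_1(\xi)=(2-2g-N)\PD[e]=(2-2g)\PD[e].$$
A Seifert surface of $\gamma$ becomes a surface in $Y$ with boundary $Ne$ and relative Chern number $c_\tau=2-2g$. Also $CZ_\tau(e^j)=-1$ for $1\le j\le s+N$. The ECH index from $e^{s+N}$ to $e^s$ is therefore
$$(2-2g)+\frac{(s+N)^2-s^2}{N}-N=2(s+1-g).$$

The spin-c structure of the class $s[e]$ has $c_1=2i\PD[e]$ with $i=s+1-g\ge g$. Since $N$ is odd, $c_1$ determines the spin-c structure. The manifold $-Y$ is $N$-surgery on the mirror of $\gamma$. By the large surgery formula \cite{OS}, the group $HF^+$ of a large surgery on a knot of genus $g$ is a tower in the spin-c structures with $c_1=\pm2i\PD[\mer]$ and $g\le i\le N/2$. Now apply (E1).
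\hfill$\square$

\subsection{Proof of the descent}

{\bf Proof of Proposition~\ref{prop:descent}: }
Let $a_0$ be the smallest period of $\lambda$. Let $C$ bound $|\alpha\cdot\gamma|$ on the finitely many orbit sets of action less than $A$. Neither constant depends on $N$. Put $E:=e^{s+N}$, so that $\A(E)=(s+N)\eta A<A$.

For large $N$, the generator $e^s$ has the smallest action in its homology class. Hence no nontrivial current starts at $e^s$. By Lemma~\ref{lem:nonzero}, $[e^s]$ is a nonzero element of $\ker U$.

{\em Step 1: Some nontrivial current from $E$ does not end at $e^s$. }Suppose otherwise. The two degrees differ by an even number, so $\p E=0$, and $[E]\ne0$ by Lemma~\ref{lem:nonzero}. In a tower $\ker U$ is one-dimensional, so Lemma~\ref{lem:tower} gives $U[E]\ne0$. Hence for each generic $z$ there is a current from $E$ to $e^s$ through $(0,z)$.

Let $z$ tend to a point of $\nu$. By our assumption the currents cannot break. So Gromov compactness gives a current from $E$ to $e^s$ which meets $\R\times\nu$, and which does not contain it. By (E2) and \eqref{eq:lkY},
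$$0<E\cdot_Y\nu-e^s\cdot_Y\nu=\gamma\cdot\nu,$$
contrary to hypothesis.

{\em Step 2: Its negative ends. }Let this current end at $\alpha e^m\ne e^s$, where $\alpha$ does not contain $e$. Then
$$\A(\alpha)<(s+N-m)\eta A\leq\A(E)<A,\qquad\alpha\cdot\gamma+m\equiv s\pmod N.$$
If $\alpha$ were empty, these relations would force $m=s$. So $\alpha$ is nonempty and $s+N-m>a_0N/A$. Together with $|\alpha\cdot\gamma|\le C$, this places $\alpha\cdot\gamma+m$ strictly between $s-N$ and $s+N$ for large $N$. Hence
\begin{equation}\label{eq:level}
\alpha\cdot\gamma=s-m\le s.
\end{equation}
For $b\in\{P,\nu\}$, formulas \eqref{eq:mono}, \eqref{eq:lkY} and \eqref{eq:level} now give
$$0\le E\cdot_Yb-(\alpha e^m)\cdot_Yb=\frac{(s+N)(b\cdot\gamma)}{N}-\alpha\cdot b-\frac{s\,(b\cdot\gamma)}{N}=\gamma\cdot b-\alpha\cdot b.$$
This proves the proposition, together with \eqref{eq:level}, when $\lambda$ is linear near $\gamma$.

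{\em Step 3: The general case. }Take the forms $\lambda_j$ of Lemma~\ref{lem:linear}. Make them nondegenerate by perturbations tending to zero, supported away from $P$, $\nu$ and the finitely many orbits of $\lambda$ of period at most $A$. We obtain nonempty orbit sets $\alpha_j$ of $\lambda_j$ with $\A(\alpha_j)<A$ and $\alpha_j\cdot\gamma\le s$.

A subsequence converges to an orbit set $\alpha$ of $\lambda$ with $\A(\alpha)\le A$. If $\alpha$ contained $\gamma$, then $\alpha_j$ would be a single orbit running once along $\gamma$. Lemma~\ref{lem:linear}(c) would then give $\alpha_j\cdot\gamma>s$, which is impossible. So $\lambda_j=\lambda$ near $\alpha$, and by nondegeneracy $\alpha_j=\alpha$ for large $j$ in the subsequence.
\hfill$\square$

\section{Right-handedness}\label{sec:rh}

\subsection{Periodic orbits}

\begin{prop}\label{prop:periodic}
Let $\lambda\in\CC$. Then any two distinct orbits have positive linking number. Every orbit satisfies $\slk=2g-1$ and $\theta>0$.
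\end{prop}

{\bf Proof: }
Suppose first that $\lambda$ is nondegenerate. By \cite{HWZ03} it has a finite energy foliation whose binding orbits have self-linking number $-1$ and index $1$, $2$ or $3$. If all of them have index $3$, the foliation is an open book whose pages are disk-like global surfaces of section. The definition of $\CC$ excludes indices $1$ and $2$. So we obtain an orbit $P$ as in Proposition~\ref{prop:genus}.

Call an orbit \emph{good} if it links positively with all other orbits. The orbit $P$ is good. Suppose some orbit is not. Among these choose $\gamma$ with $n=\gamma\cdot P$ minimal, and subject to this with minimal period. Let $\nu\ne\gamma$ satisfy $\gamma\cdot\nu\le0$.

All orbits $a\ne P$ with $a\cdot P<n$ are good, so $\slk(\gamma)=2g-1$ by Proposition~\ref{prop:genus}. If $g\ge1$, then $\theta(\gamma)>2g-1$ because $\rho(\gamma)>0$. If $g=0$, then $\theta(\gamma)>0$ because $\lambda\in\CC$. So Proposition~\ref{prop:descent} gives a nonempty orbit set $\alpha$ with
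$$\A(\alpha)<\A(\gamma),\qquad\alpha\cdot P\le n,\qquad\alpha\cdot\nu\le0.$$
Every orbit pairs positively with $P$, including $P$ itself. By the choice of $\gamma$, all orbits in $\alpha$ are therefore good. In particular $\nu$ is not one of them, so $\alpha\cdot\nu>0$. This is a contradiction. Hence all orbits are good, and Proposition~\ref{prop:genus} gives $\slk=2g-1$ for all of them.

To remove the nondegeneracy assumption, we check that $\CC$ is $C^\infty$-open. Being positively rotating is an open condition, with locally uniform constants. So if $\lambda_k\to\lambda\in\CC$, then any orbits $a_k$ of $\lambda_k$ with $\rho\le1$ have bounded periods. A subsequence converges to an $r$-fold cover of an orbit $a$ with $\rho(a)\le1$. In the limit, each pair of the $r$ strands of $a_k$ rotates like the linearized flow along $a$, and so does the linearized flow along each strand. Hence $\theta(a_k)\to r^2\theta(a)>0$, which proves openness.

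Given two orbits of $\lambda\in\CC$, we can now perturb $\lambda$ to a nondegenerate form in $\CC$ for which they are still orbits. This gives the claims on linking numbers and on $\slk$. Finally, $\theta=\slk+\rho>0$ whenever $\rho>1$, and by assumption otherwise.
\hfill$\square$

\subsection{Invariant measures}

Invariant measures need not be limits of periodic orbits, and limits of positive linking numbers could vanish after normalization. We overcome both difficulties by perturbations which are only $C^0$-small but stay in $\CC$. They are related to the plugs of \cite{ABHS}.

A \emph{box} at a point $x$ is a chart $[0,\epsilon]\times D_r$, where $D_r\subset\C$ is an open disk of radius $r$ centered at $x$, in which $\lambda=dt+\lambda_0$ with $\lambda_0$ the radial primitive of the area form. To insert a \emph{plug} is to replace $\lambda$ by $(1-b(t)h(w))dt+\lambda_0$. Here $b$ is a fixed bump function of integral one, and $h$ is a compactly supported Hamiltonian on $D_r$. Trajectories crossing the box are then displaced by the time-one map of $h$. We use two kinds of plugs, each avoiding a given finite set $F\subset D_r$.
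\begin{itemize}
\item A \emph{closing plug} exchanges two given points outside $F$. It rotates a thin ellipse around the segment joining them by half a turn, and is cut off through concentric ellipses. If necessary we bend the ellipse slightly, by an area preserving map $C^1$-close to the identity, so that the support misses $F$.
\item A \emph{twisting plug} rotates a disk concentric with $D_r$, of radius at least $r/2$, by one negative full turn. It is cut off in a thin annulus which misses $F$.
\end{itemize}
In both cases the Hamiltonian vector field of $h$ is $O(r)$. Up to the indicated conjugations, its linearized flow is a rotation by at most one turn composed with a shear. So it turns vectors by a universally bounded amount, however thin the ellipse or annulus.

\begin{lemma}\label{lem:plug}
Let $\lambda\in\CC$, and fix disjoint boxes at finitely many nonperiodic points. If $r$ is small enough, then every form obtained by inserting at most one plug into each box lies in $\CC$.
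\end{lemma}

{\bf Proof: }
For small $r$ the new form is contact and isotopic to $\lambda$, and its Reeb field is $O(r)$-close to $R$. Fix $T_*>0$. The centers are nonperiodic, so for small $r$ no trajectory returns to a box within time $T_*$ after leaving it.

Cut a trajectory of duration $T$ at its passages through the boxes, of which there are $O(T/T_*+1)$. Each piece outside the boxes obeys the rotation estimate for $\lambda$. Each passage costs a bounded amount of rotation. If $T_*$ is large, the total rotation is thus at least $\kappa T/2-C'$, so the new form is positively rotating.

An orbit meeting a box has period at least $T_*$, hence $\rho\ge\kappa T_*/2>1$ for large $T_*$. All other orbits are orbits of $\lambda$, with unchanged $\rho$ and $\theta$.
\hfill$\square$

\medskip
{\bf Proof of Theorem A: }
A right-handed flow has $\theta>0$ on all orbits, so the condition is necessary. Conversely, let $\lambda\in\CC$. By Proposition~\ref{prop:periodic} we have $\theta>0$ on all orbits.

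Let $\mu_1,\mu_2$ be as in Definition~\ref{def:rh}. Let $p\in{\rm supp}\,\mu_1$ and $q\in{\rm supp}\,\mu_2$ be recurrent generic points on different trajectories. Such a point is nonperiodic unless its measure is carried by an orbit. Write $k_1=k(T,p)$ and $k_2=k(S,q)$.

{\em Case 1: The two supports share a nonperiodic point $x$. }Then $p$ and $q$ are nonperiodic. Moving $x$ along its trajectory, we may assume that $x,p,q$ are distinct. Take disjoint boxes at these points as in Lemma~\ref{lem:plug}.

Insert closing plugs at $p$ and $q$ which close up the two trajectories and avoid their other crossings. This makes $k_1$ and $k_2$ orbits. Then insert a twisting plug at $x$ whose annulus misses both loops. The loops remain orbits, and their linking number drops by $m_1m_2$, where $m_i$ counts the crossings of $k_i$ with the rotated disk. Proposition~\ref{prop:periodic}, applied to the new form, gives
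$$\lk(k_1,k_2)>m_1m_2.$$
The rotated disk contains $D_{r/2}$, and $x$ lies in both supports. So $\liminf m_1/T>0$ and $\liminf m_2/S>0$.

{\em Case 2: The two supports share no nonperiodic point. }If $p$ is nonperiodic, it lies outside ${\rm supp}\,\mu_2$. Take a small box at $p$ disjoint from that support. Cut $k_1$ at its successive returns to the bottom disk of the box, and close each piece inside the box. This writes $k_1$ as a sum of $m_1$ loops, up to a cycle contained in the box, and $\liminf m_1/T>0$. If $p$ is periodic, then $k_1$ is already a sum of $m_1$ copies of an orbit, again with $\liminf m_1/T>0$. Treat $k_2$ in the same way, obtaining $m_2$ loops.

Each of the two trajectories avoids the box of the other, so the cycles in the boxes contribute nothing to $\lk(k_1,k_2)$. Given one loop from each sum, at most two closing plugs make both of them orbits. By Lemma~\ref{lem:plug} and Proposition~\ref{prop:periodic} they link at least once. Hence
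$$\lk(k_1,k_2)\ge m_1m_2.$$

In both cases $\liminf\lk(k_1,k_2)/(TS)>0$.
\hfill$\square$

\medskip
{\bf Proof of Theorem B: }
Up to a time change, the flow is the Reeb flow of a tight contact form, all of whose orbits have index at least $3$ \cite{HWZ98}. Trivialize the normal bundle of the flow by the quaternionic multiples of the unit normal. In this frame the angular velocity of a vector under the linearized flow is a positive multiple of the sum of two normal curvatures \cite{GS,CE}. So the form is positively rotating, and Theorem A applies.
\hfill$\square$

\section{The invariant $\J_2$}\label{sec:J}

\subsection{$J^+$ as a self-linking number}

Below the first critical value, the Levi-Civita regularization of a planar Stark-Zeeman system is a smooth magnetic system whose Hill's region is a closed disk \cite{CFK}. Its energy surface $\mathcal S\cong S^3$ is oriented as the boundary of the sublevel set. An immersed loop $L$ in the open disk has a tangent lift $\hat L\subset\mathcal S$. The next lemma is a version, for $S^3$, of Arnold's interpretation of $J^+$ as a Bennequin invariant \cite{Ar}.

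\begin{lemma}\label{lem:J}
If $L$ is a generic immersion and $\hat L$ is an orbit, then $J^+(L)=\slk(\hat L)+1$.
\end{lemma}

{\bf Proof: }
Let $V$ be the vector field on $\mathcal S$ which rotates the velocity. For any generic immersion $L$, let $b(L)$ be the linking number of $\hat L$ with its push-off along $V$.

As a section of the normal bundle of the flow, $V$ vanishes only on the zero velocity circle. Near this circle use coordinates $(a,v_1,v_2)$, where $a$ is arclength along the boundary of Hill's region and $v_1,v_2$ are the tangential and normal velocities. Let $f\ne0$ be the normal force. Modulo the flow direction,
$$V=\bigl(-v_2+O(|v|^2)\bigr)\p_{v_1}-\bigl(v_1^2/f+O(|v|^3)\bigr)\p_a .$$
On a small meridian of the circle this misses a ray, so it has degree zero. Hence $V$ can be modified near the circle to a nowhere vanishing section. It follows that $b(L)=\slk(\hat L)$ for orbits.

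It remains to show that $b=J^+-1$. This is a statement about curves in a disk, so we may compute with harmonic oscillators. The number $b$ is unchanged by triple points and inverse self-tangencies. A circle lifts to a Hopf fiber, so it has $b=-1$, and two nearby concentric circles with equal orientation have lifts with linking number $-1$. Two ellipses with equal orientation meeting in four points lift to Hopf fibers, with linking number $+1$. So a direct tangency which creates two double points raises the linking number of two lifts by $1$. Such a self-tangency therefore raises $b$ by $2$, just as it does $J^+$.

By the Whitney-Graustein theorem, $b-J^+$ depends only on the rotation number. Neither term depends on the orientation of $L$. The closed spiral with $w\ge1$ turns and $w-1$ double points has $b=-w^2+(w-1)$, and $J^+=-w(w-1)$ by \cite{CFK}. The figure eight has $J^+=0$. It is an orbit of the $1:2$ oscillator, whose lift has $\slk=-1$. So $b-J^+=-1$ for every rotation number.
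\hfill$\square$

\medskip
{\bf Proof of Theorem C: }
By definition, $\J_2(K)=J^+(L)$, where $L$ is the projection of $\gamma$ to the Levi-Civita plane. Lemma~\ref{lem:J} and Proposition~\ref{prop:periodic} give
$$\J_2(K)=\slk(\gamma)+1=2g(\gamma).$$
By Theorem B the flow is right-handed, and we use two results of Ghys \cite{Gh}. First, $\gamma$ binds an open book whose pages are global surfaces of section. The pages have genus $g(\gamma)$.

Second, asymptotic linking extends to a continuous bilinear form on the compact set of invariant probability measures, and for a right-handed flow this form is positive. On the measure carried by $\gamma$ its diagonal value is $\theta(\gamma)/T^2$. So $\theta(\gamma)/T^2$ lies between two positive constants. The estimate now follows from $\J_2(K)=\theta(\gamma)-\rho(\gamma)+1$, since $0<\rho(\gamma)=O(T)$ and $T$ is bounded away from zero.
\hfill$\square$

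\subsection{Further discussion}

{\bf Constraints on families. }
For the systems of Theorem C, the invariant $\J_2$ is nonnegative, and only orbits of bounded action can have a given value of it. So each Stark-Zeeman homotopy class contains only orbits of bounded action. If the winding number of $K$ around the origin is odd, then $\J_2=2\J_1-1$ by \cite{CFK}, so $\J_1(K)=g+\frac12$.

{\bf Other mass ratios. }
The proof of Theorem C uses convexity only to place the regularized contact form in the open class $\CC$. The theorem therefore extends to the restricted three-body problem at any mass ratio and subcritical energy where this weaker condition holds. We have not verified it beyond the convex cases cited in the Introduction and their small perturbations.

{\bf Geodesic flows. }
By Sturm comparison, the geodesic flow of any positively curved metric on $S^2$ lifts to a positively rotating tight Reeb flow on $S^3$. Theorem A thus decides its right-handedness from the lifted closed geodesics of index at most $2$, which have bounded length. For spheres of revolution a criterion was given in \cite{DR}.

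{\bf The rotation hypothesis. }
The uniform rate $\kappa$ is essential in Lemma~\ref{lem:plug}. We do not know whether a dynamically convex Reeb flow must be right-handed when it has a nonperiodic invariant measure of zero mean rotation.

\begin{thebibliography}{99}
\small
\bibitem{ABHS} A.~Abbondandolo, B.~Bramham, U.~Hryniewicz, P.~Salom\~ao, \emph{Systolic ratio, index of closed orbits and convexity for tight contact forms on the three-sphere}, Compos. Math. 154 (2018).
\bibitem{AFFHK} P.~Albers, J.~Fish, U.~Frauenfelder, H.~Hofer, O.~van Koert, \emph{Global surfaces of section in the planar restricted 3-body problem}, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem{Ar} V.~I.~Arnold, \emph{Topological invariants of plane curves and caustics}, AMS, 1994.
\bibitem{BE} J.~Baldwin, J.~Etnyre, \emph{Admissible transverse surgery does not preserve tightness}, Math. Ann. 357 (2013).
\bibitem{CE} J.~Chaidez, O.~Edtmair, \emph{3D convex contact forms and the Ruelle invariant}, Invent. Math. 229 (2022).
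\bibitem{CFK} K.~Cieliebak, U.~Frauenfelder, O.~van Koert, \emph{Periodic orbits in the restricted three-body problem and Arnold's $J^+$-invariant}, Regul. Chaotic Dyn. 22 (2017).
\bibitem{CG} D.~Cristofaro-Gardiner, \emph{The absolute gradings on embedded contact homology and Seiberg-Witten Floer cohomology}, Algebr. Geom. Topol. 13 (2013).
\bibitem{De} P.~Dehornoy, \emph{Which geodesic flows are left-handed?}, arXiv:1501.02909.
\bibitem{DR} P.~Dehornoy, A.~Rechtman, \emph{Left-handed geodesic flow of spheres of revolution}, arXiv:2506.19979.
\bibitem{EN} D.~Eisenbud, W.~Neumann, \emph{Three-dimensional link theory and invariants of plane curve singularities}, Princeton, 1985.
\bibitem{El} Y.~Eliashberg, \emph{Topology of 2-knots in $\R^4$ and symplectic geometry}, The Floer memorial volume, Birkh\"auser, 1995.
\bibitem{FH} A.~Florio, U.~Hryniewicz, \emph{Quantitative conditions for right-handedness of flows}, arXiv:2106.12512.
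\bibitem{Ge} H.~Geiges, \emph{An introduction to contact topology}, Cambridge, 2008.
\bibitem{Gh} \'E.~Ghys, \emph{Right-handed vector fields \& the Rademacher function}, Jpn. J. Math. 4 (2009).
\bibitem{GS} C.~Grotta-Ragazzo, P.~Salom\~ao, \emph{The Conley-Zehnder index and the saddle-center equilibrium}, J. Differential Equations 220 (2006).
\bibitem{HWZ95} H.~Hofer, K.~Wysocki, E.~Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II}, Geom. Funct. Anal. 5 (1995).
\bibitem{HWZ98} H.~Hofer, K.~Wysocki, E.~Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998).
\bibitem{HWZ03} H.~Hofer, K.~Wysocki, E.~Zehnder, \emph{Finite energy foliations of tight three-spheres and Hamiltonian dynamics}, Ann. of Math. 157 (2003).
\bibitem{Hr} U.~Hryniewicz, \emph{Systems of global surfaces of section for dynamically convex Reeb flows on the 3-sphere}, J. Symplectic Geom. 12 (2014).
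\bibitem{HSS} U.~Hryniewicz, P.~Salom\~ao, R.~Siefring, \emph{On the knot types of periodic Reeb orbits of dynamically convex contact forms}, arXiv:2512.08190.
\bibitem{Hu1} M.~Hutchings, \emph{Lecture notes on embedded contact homology}, arXiv:1303.5789.
\bibitem{Hu2} M.~Hutchings, \emph{Mean action and the Calabi invariant}, J. Mod. Dyn. 10 (2016).
\bibitem{HT} M.~Hutchings, C.~H.~Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. 17 (2013).
\bibitem{KM} P.~Kronheimer, T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge, 2007.
\bibitem{KM2} P.~Kronheimer, T.~Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).
\bibitem{KLT} \c{C}.~Kutluhan, Y.-J.~Lee, C.~H.~Taubes, \emph{HF=HM I--V}, Geom. Topol. 24 (2020).
\bibitem{LT} Y.-J.~Lee, C.~H.~Taubes, \emph{Periodic Floer homology and Seiberg-Witten Floer cohomology}, J. Symplectic Geom. 10 (2012).
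\bibitem{LS1} L.~Liu, P.~Salom\~ao, \emph{Finite energy foliations and global dynamics in the restricted three-body problem}, arXiv:2506.17867.
\bibitem{LS2} L.~Liu, P.~Salom\~ao, \emph{Birkhoff conjecture and finite energy foliations in Hill's lunar problem}, arXiv:2606.12912.
\bibitem{OS} P.~Ozsv\'ath, Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).
\bibitem{Sc} S.~Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957).
\bibitem{Ta} C.~H.~Taubes, \emph{Embedded contact homology and Seiberg-Witten Floer cohomology I--V}, Geom. Topol. 14 (2010).
\bibitem{Th} W.~Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 339 (1986).
\end{thebibliography}

\end{document}
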